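\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,url}
\usepackage{booktabs,float}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sij}{\ensuremath{S_{i \rightarrow j}}}

\begin{document}

\title{The exact repair trade-off for regenerating codes}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

\begin{abstract}
We determine the optimal trade-off between storage and repair bandwidth for exact repair regenerating codes, for all parameters $(N,k,d)$ and without assuming linearity. It is the trade-off attained by cascade codes, as conjectured by Elyasi and Mohajer. The answer was known for $k=d$ and for $k \leq 3$. For the proof we assign a cost to each chain rule expansion of the entropy of a collection of nodes. Exact repair turns one expansion into another, and the outer bound follows because the second cannot cost less than the optimum.
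\end{abstract}

\section{Introduction}

In the model of Dimakis, Godfrey, Wu, Wainwright and Ramchandran \cite{DGWWR10}, an $(N,k,d)$ regenerating code spreads a file of size $B$ over $N$ nodes of capacity $\alpha$. Any $k$ nodes determine the file, and a lost node is replaced by downloading an amount $\beta$ from each of any $d$ surviving nodes. The basic problem is to find the largest $B$ for given $\alpha$ and $\beta$. Under functional repair the replacement may differ from the lost node, and the answer \cite{DGWWR10} is the smallest of the cut-set bounds
\begin{equation} \label{eqfr}
B \leq (k-\ell)\alpha + \binom{\ell}{2} \beta + \ell (d+1-k) \beta, \qquad 0 \leq \ell \leq k.
\end{equation}
Under exact repair the replacement must equal the lost node. Shah et al.\ \cite{SRKR12} showed that most points of (\ref{eqfr}) are then not attained. Tian \cite{T14} found the exact repair trade-off for $(4,3,3)$, which has a nonvanishing gap with (\ref{eqfr}).

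Outer bounds for general parameters followed in \cite{SSK13}, \cite{D14}, \cite{MT15}, \cite{SPK16}. They are tight for $k=3$, see \cite{SPK16}. Duursma \cite[Theorem 3.3]{D15} bounded $B$ in terms of shortened subcodes, and made the bound explicit for linear codes \cite[Theorem 4.2]{D15}. For $k=d$ and $n=d+1$ the explicit bound reads
\begin{equation} \label{eqkd}
\binom{m+1}{2} B \leq \binom{m}{2} n \alpha + \binom{n}{2} \beta, \qquad 1 \leq m \leq k.
\end{equation}
The linear case with $k=d$ was also settled in \cite{PK15} and \cite{EMT15}, and (\ref{eqkd}) is attained by layered codes \cite{TSAVK15} and determinant codes \cite{EM16}. Recently Tian \cite{T26} proved (\ref{eqkd}) for arbitrary codes, by replacing the subspace intersections of \cite{D15} with conditional copies.

For $k<d$ the best known constructions are the cascade codes of Elyasi and Mohajer \cite{EM19} and the moulin codes of Duursma, Li and Wang \cite{DLW20}, which have the same parameters. Elyasi and Mohajer conjectured that these parameters are optimal. To our knowledge this was open for all $4 \leq k < d$, even for linear codes.

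We prove the conjecture for all parameters and for arbitrary codes. The new outer bound is attained by linear codes, so it implies every homogeneous bound on $B$ in terms of $\alpha$ and $\beta$ that holds for linear codes, in particular those of \cite{D15}. Appendix \ref{Aex} works out the cases $k=d$ and $(k,d)=(4,5)$.

The proof borrows several ideas. Applying the chain rule to ordered nodes and to the helper data $\Sij$ with $i<j$ is the starting point of \cite{D15}. Auxiliary variables obtained by conditional sampling go back to \cite{ZY98} and are used for regenerating codes in \cite{T26}. We average over permutations of the nodes as in \cite{T14}, pass to type classes as in \cite{CY02}, and stagger independent copies as in block Markov coding \cite{CE79}. The new ingredients are the cost of a chain and the identity of Proposition \ref{P2} that makes the optimal cost cancel.

\subsection{Notation} \label{S:1}

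Let $1 \leq k \leq d < N$, and put
\[
n = d+1, \qquad r = d-k, \qquad K = k(r+1) + \binom{k}{2}.
\]
All random variables take finitely many values. We write $[a,b]=\{a,\ldots,b\}$. For the outer bound we keep $n$ of the $N$ nodes, so that each node has a single set of helpers. It is therefore irrelevant whether helper data depend on the set of helpers. The file $M$, the node contents $W_j$ and the helper data $\Sij$ satisfy $H(M)=B$ and, for distinct $i,j \in [1,n]$,
\[
\begin{array}{llll}
\text{(Storage)} \quad &H(W_j) \leq \alpha, \quad &H(W_j|M) = 0, \quad &H(M|W_J) = 0 ~\text{ for } |J| = k, \\[.5ex]
\text{(Repair)} &H(\Sij) \leq \beta, \quad &H(\Sij|W_i) = 0, \quad &H(W_j|S_{[1,n] \backslash j \rightarrow j}) = 0,
\end{array}
\]
where $W_J = (W_j : j \in J)$ and $S_{I \rightarrow j} = (\Sij : i \in I)$. We write $\bar\alpha$, $\bar\beta$ and $\bar B$ for the averages of $H(W_j)$, of $H(\Sij)$, and of $H(W_J)$ with $|J|=k$. Thus $\bar\alpha \leq \alpha$, $\bar\beta \leq \beta$ and $\bar B = B$.

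For $0 \leq m \leq k$, and with $0^0=1$, let
\begin{equation} \label{eqcas}
\alpha_m = \sum_{q=0}^m r^{m-q} \binom{k}{q}, \qquad
\beta_m = \sum_{q=1}^m r^{m-q} \binom{k-1}{q-1}, \qquad
B_m = k \alpha_m - \binom{k}{m+1}.
\end{equation}
We use the following result (\cite[Theorem 1]{EM19}, also the main theorem of \cite{DLW20}). For $1 \leq m \leq k$, and over every finite field with at least $N$ elements, there is a linear exact repair $(N,k,d)$ code with $(\alpha,\beta,B)=(\alpha_m,\beta_m,B_m)$. The triple $(\alpha_0,\beta_0,B_0)=(1,0,0)$ stands for unused storage.

\subsection{Outline and Results}

Order the nodes and arrange the $K$ variables $\Sij$ with $i<j$ and $j \geq r+2$ in a trapezoid, as in Table \ref{Tab1}. Each row consists of functions of one node, which we call marks. Let $Z$ be the collection of all $n$ nodes with their marks. Let $Y$ be the collection of the last $k$ nodes, each with its own content as one more mark. In both collections the nodes are taken from independent files, and we average over all orderings.

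\begin{table}[H]
\begin{center}
\begin{tabular}{c@{\hspace{8mm}}cccc}
\toprule
 &3 &4 &5 &6 \\
\midrule
$W_1$ &$S_{1 \rightarrow 3}$ &$S_{1 \rightarrow 4}$ &$S_{1 \rightarrow 5}$ &$S_{1 \rightarrow 6}$ \\
$W_2$ &$S_{2 \rightarrow 3}$ &$S_{2 \rightarrow 4}$ &$S_{2 \rightarrow 5}$ &$S_{2 \rightarrow 6}$ \\
\midrule
$W_3$ &$(W_3)$ &$S_{3 \rightarrow 4}$ &$S_{3 \rightarrow 5}$ &$S_{3 \rightarrow 6}$ \\
$W_4$ &$\cdot$ &$(W_4)$ &$S_{4 \rightarrow 5}$ &$S_{4 \rightarrow 6}$ \\
$W_5$ &$\cdot$ &$\cdot$ &$(W_5)$ &$S_{5 \rightarrow 6}$ \\
$W_6$ &$\cdot$ &$\cdot$ &$\cdot$ &$(W_6)$ \\
\bottomrule
\end{tabular}
\end{center}
\caption{Nodes and marks for $(k,d)=(4,5)$. The marks in parentheses occur only in $Y$.}
\label{Tab1}
\end{table}

In Section \ref{Sref}, we attach to a nonincreasing function $\psi \geq 0$ a cost $\Omega$ for variables with marks. In Section \ref{Sout}, the repair condition bounds $\Omega(Z)$ in terms of $\Omega(Y)$. In the other direction, $Y$ is obtained from $Z$ by an operation $T$ that deletes some marks at random and adds one, and this bounds $\Omega(Y)$ in terms of $\Omega(Z)$. The two costs cancel, so neither has to be computed.

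\medskip

(Theorem \ref{T1}) If $\psi(q) \geq (T\psi)(q) + \lambda - q$ for $0 \leq q \leq k$, then
\[
\psi(0) B \leq n (\psi(0) - \lambda) \alpha + K \beta.
\]

In Section \ref{Sopt}, we choose $\psi$ and $\lambda$ such that equality holds at two consecutive triples (\ref{eqcas}).

\medskip

(Theorem \ref{T2}) For every exact repair regenerating code, and for $1 \leq m \leq k$,
\[
(\alpha_{m-1} \beta_m - \alpha_m \beta_{m-1}) B \leq (B_{m-1} \beta_m - B_m \beta_{m-1}) \alpha + (\alpha_{m-1} B_m - \alpha_m B_{m-1}) \beta.
\]

(Corollary \ref{C1}) These $k$ inequalities and $B \leq k\alpha$ describe the optimal trade-off, for every $N > d$.

\section{Refinement of the chain rule} \label{Sref}

Fix a nonincreasing function $\psi : [0,k] \rightarrow \mathbb{R}_{\geq 0}$. A \emph{marked variable} $X = (U; R_1, \ldots, R_k)$ is a random variable $U$ together with $k$ functions $R_e$ of $U$, its \emph{marks}. We call $e$ the label of $R_e$. A mark may be constant. Put
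\[
H(X) = H(U), \qquad \sigma(X) = \sum_{e=1}^k H(R_e).
\]
The sum $X+X'$ is formed from independent copies of $X$ and $X'$, even if these were given on a common probability space. It is the variable $(U,U')$ with marks $(R_e,R'_e)$. The sum of $u$ copies of $X$ is written $uX$.

A \emph{chain} for $X$ is a finite sequence of random variables $V_1, V_2, \ldots$, jointly distributed with $U$, that together determine $U$. The $V_t$ need not be functions of $U$. Step $t$ of the chain has \emph{size} $h_t$ and \emph{thresholds} $h_{t,e}$, where
\begin{equation} \label{eqh}
\begin{array}{lclcl}
h_t &= &I(U; V_t | V_{<t}) &= &H(V_t | V_{<t}) - H(V_t | V_{<t}, U), \\[.5ex]
h_{t,e} &= &I(U; V_t | V_{<t}, R_e) &= &H(V_t | V_{<t}, R_e) - H(V_t | V_{<t}, U).
\end{array}
\end{equation}
Thus $0 \leq h_{t,e} \leq h_t$. For $0 \leq z < h_t$ let $Q_t(z) = \{ e : h_{t,e} \leq z \}$. The \emph{cost} of the chain is
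\[
\sum_t \int_0^{h_t} \psi( |Q_t(z)| ) \, dz.
\]
As an illustration, let $U$ be a vector space with subspaces $R_e$, with dimension in the role of entropy, and let the $V_t$ form a basis. Every step has size one, and $e \in Q_t(z)$ means that $R_e$ contains a vector whose last nonzero coordinate is in position $t$. Each position is charged according to the number of subspaces that have a pivot there.

\begin{lemma} \label{L1}
(a) For every chain,
\[
\sum_t \int_0^{h_t} dz = H(X), \qquad \sum_t \int_0^{h_t} |Q_t(z)| \, dz = \sigma(X).
\]
(b) The cost of a step is at most $\psi(0)$ times its size. It does not increase if the size and the thresholds are lowered.
\end{lemma}
\begin{proof}
By the chain rule, $\sum_t h_t = H(U)$ and $\sum_t h_{t,e} = H(U|R_e)$. The set of $z$ with $e \in Q_t(z)$ has length $h_t - h_{t,e}$, and these lengths add up to $H(R_e)$. This proves (a). Lowering the size shortens the interval of integration and lowering the thresholds enlarges $Q_t(z)$. Since $\psi$ is nonnegative and nonincreasing, (b) follows.
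\end{proof}

Let $\omega(X)$ be the infimum of the costs of all chains for $X$. Then $0 \leq \omega(X) \leq \psi(0) H(X)$. A chain for $X$ followed by an independent chain for $X'$ is a chain for $X+X'$ with the same sizes and thresholds. Hence $\omega(X+X') \leq \omega(X)+\omega(X')$, and by Fekete's lemma the limit
\[
\Omega(X) = \lim_{u \rightarrow \infty} \frac{\omega(uX)}{u} \leq \omega(X)
\]
exists. It satisfies $\Omega(uX) = u\,\Omega(X)$. By clearing denominators we extend $H$, $\sigma$ and $\Omega$ to formal combinations of marked variables with nonnegative rational coefficients. On such combinations $H$ and $\sigma$ are linear, and $\Omega$ is finite, homogeneous and subadditive.

The next two lemmas compare dependent variables with their independent sum, one in each direction. Call $X$ \emph{symmetric} if $U$ is uniform on a finite set, and this set has a transitive group of permutations that preserves, for each $e$, the partition into the fibers of $R_e$. A sum of symmetric marked variables is symmetric.

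\begin{lemma} \label{L2}
Let $X^l = (U^l; R^l_1, \ldots, R^l_k)$, $1 \leq l \leq L$, be symmetric marked variables on a common probability space. Let $X$ be the variable $U = (U^1, \ldots, U^L)$ with marks $R_e = (R^1_e, \ldots, R^L_e)$. Then
\[
\Omega(X^1 + \cdots + X^L) \leq \Omega(X) + \psi(0) \Big( \sum_l H(U^l) - H(U) \Big).
\]
\end{lemma}
\begin{proof}
The hypotheses hold for $u$ independent copies of the whole system. So it is enough to prove the inequality with $\omega$ on both sides.

Let $V_1, V_2, \ldots$ be a chain for $X$. Choose $g_l$ uniformly in the group of $X^l$, independently for each $l$ and independently of $U$ and the chain. Put $g = (g_1, \ldots, g_L)$ and $\tilde U = (g_1 U^1, \ldots, g_L U^L)$. By transitivity the components of $\tilde U$ are independent and uniform. So $\tilde U$, with the marks $\tilde R_e$ computed from its components, is a copy of $X^1 + \cdots + X^L$.

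Given $g$, the variables $\tilde U$ and $U$ determine each other, and so do $\tilde R_e$ and $R_e$. Therefore $g, V_1, V_2, \ldots$ is a chain for the sum. Its first step has size $I(\tilde U; g) = \sum_l H(U^l) - H(U)$. The other steps have the same sizes and thresholds as in the given chain. Now use Lemma \ref{L1}(b) for the first step.
\end{proof}

\begin{lemma} \label{L3}
Let $X$ and $X^1, \ldots, X^L$ be marked variables on a common probability space, such that each $U^l$ is a function of $U$ and
\begin{equation} \label{eqdet}
H(R^l_e \,|\, R_e, U^1, \ldots, U^{l-1}) = 0 \qquad \text{for all $l$ and $e$.}
\end{equation}
Then
\[
\Omega(X) \leq \Omega(X^1 + \cdots + X^L) + \psi(0) H(U | U^1, \ldots, U^L).
\]
\end{lemma}
\begin{proof}
Again the hypotheses pass to independent copies, so it is enough to prove the inequality with $\omega$ on the right. Fix a chain for $X^1 + \cdots + X^L$, with sizes $h_t$, thresholds $h_{t,e}$ and cost $\gamma$. For $u \geq L$, write $uX$ as $\mathbf{U} = (U_1, \ldots, U_u)$ with marks $\mathbf{R}_e$, and let $U^l_s$ be the value of $U^l$ in copy $s$. For $L \leq i \leq u$ put
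\[
D_i = (U^1_i, \; U^2_{i-1}, \; \ldots, \; U^L_{i-L+1}).
\]
The entries of $D_i$ come from different copies, so $D_i$ with its marks is a copy of $X^1 + \cdots + X^L$.

We build a chain for $uX$. The first step is $(U_1, \ldots, U_{L-1})$. It is followed by rounds $i = L, \ldots, u$. Let $P_i$ denote all variables of the chain before round $i$. Round $i$ is a sequence $V_1, V_2, \ldots$ that is drawn from the conditional distribution of the fixed chain given $D_i$, and that is conditionally independent of $(\mathbf{U}, P_i)$ given $D_i$. In particular, round $i$ determines $D_i$. The last step is $\mathbf{U}$.

Consider the $l$th entry of $D_i$, which comes from copy $s = i-l+1$. For $l' < l$, the variable $U^{l'}_s$ is determined by $P_i$. Indeed, for $s<L$ it is determined by the first step, and for $s \geq L$ it is an entry of $D_{s+l'-1}$, with $L \leq s+l'-1 < i$. By (\ref{eqdet}), the pair $(P_i, \mathbf{R}_e)$ determines the $e$th mark $R'_e$ of $D_i$. For step $t$ of round $i$ we thus have
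\begin{align*}
H(V_t | V_{<t}, P_i) &\leq H(V_t | V_{<t}), \\
H(V_t | V_{<t}, P_i, \mathbf{R}_e) &\leq H(V_t | V_{<t}, R'_e), \\
H(V_t | V_{<t}, P_i, \mathbf{U}) &= H(V_t | V_{<t}, D_i).
\end{align*}
By (\ref{eqh}) this step has size at most $h_t$ and thresholds at most $h_{t,e}$. By Lemma \ref{L1}(b) each round costs at most $\gamma$.

The first step has size $(L-1) H(U)$. After the rounds, all $U^l_s$ with $s \leq u-L+1$ are determined, so the last step has size at most $u H(U | U^1, \ldots, U^L) + (L-1) H(U)$. Altogether
\[
\omega(uX) \leq u \gamma + \psi(0) \big( u H(U | U^1, \ldots, U^L) + 2(L-1) H(U) \big).
\]
Divide by $u$, let $u \rightarrow \infty$, and take the infimum over the fixed chain.
\end{proof}

\section{A family of exact repair outer bounds} \label{Sout}

For a marked variable $X = (U; R_1, \ldots, R_k)$, a set of labels $A$ and a label $e \notin A$, define $X^{A,e}$ as follows. The variable $U$ and the marks with label in $A$ are kept, the mark with label $e$ is replaced by $U$, and all other marks are made constant. This operation commutes with sums.

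For a node $i$, a set of labels $F$ and an injection $f : F \rightarrow [1,n] \backslash i$, let $X(i,f)$ be the variable $W_i$ with marks $S_{i \rightarrow f(e)}$ for $e \in F$, and constant marks otherwise. We form the averages
\[
\begin{array}{ll}
X_b = \text{average of $X(i,f)$ over all $(i,f)$ with $|F| = b$,} &0 \leq b \leq k, \\[.5ex]
Y_b = \text{average of $X(i,f)^{F,e}$ over all $(i,f,e)$ with $|F| = b$ and $e \notin F$,} \quad &0 \leq b \leq k-1.
\end{array}
\]
The two collections in Table \ref{Tab1} are
\[
Z = r X_k + \sum_{b=0}^k X_b, \qquad Y = \sum_{b=0}^{k-1} Y_b.
\]
Since $H(X_b) = \bar\alpha$ and $\sigma(X_b) = b \bar\beta$,
\begin{equation} \label{eqZ}
H(Z) = n \bar\alpha, \qquad \sigma(Z) = K \bar\beta.
\end{equation}

We apply Lemmas \ref{L2} and \ref{L3} to the code.

\begin{proposition} \label{P1}
If all $X(i,f)$ are symmetric, then
\[
\Omega(Z) \leq \Omega(Y) + \psi(0) ( n \bar\alpha - \bar B ).
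\]
\end{proposition}
\begin{proof}
Choose an ordering of the nodes, and number them $1$ to $n$ in that order. Choose also a bijection between the last $k$ nodes $j \in [r+2,n]$ and the $k$ labels, and use it to index marks by $j$. Define marked variables
\[
\begin{array}{lll}
E^i, &1 \leq i \leq n: &\text{$W_i$, with mark $\Sij$ for $j > i$ and constant marks for $j \leq i$;} \\[.5ex]
G^i, &r+2 \leq i \leq n: &\text{the same as $E^i$, except that mark $i$ is $W_i$;} \\[.5ex]
C: & &\text{$W_{[1,n]}$, with marks $S_{[1,j-1] \rightarrow j}$.}
\end{array}
\]
The hypotheses of Lemma \ref{L2} hold for $C$ and $E^1, \ldots, E^n$. Those of Lemma \ref{L3} hold for $C$ and the sequence $G^n, G^{n-1}, \ldots, G^{r+2}$. To check (\ref{eqdet}) for $G^i$, note that for $j>i$ the mark $\Sij$ is part of $S_{[1,j-1] \rightarrow j}$, and that for $j=i$ the repair condition gives
\[
H(W_i \,|\, S_{[1,i-1] \rightarrow i}, W_{[i+1,n]}) = 0.
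\]
The error terms in the two lemmas add up to
\begin{equation} \label{eqerr}
\psi(0) \Big( \sum_i H(W_i) - H(W_{[r+2,n]}) \Big).
\end{equation}

Now take an independent copy of the code for each of the $n! \, k!$ choices, and replace each of $C$, $E^i$, $G^i$ by its sum over all choices. The hypotheses of both lemmas still hold, and the error terms add. The sum of the $E^i$ over all choices is $n! \, k! \, X_{\min(k,n-i)}$, and that of the $G^i$ is $n! \, k! \, Y_{n-i}$. Summation over $i$ gives $n! \, k! \, Z$ and $n! \, k! \, Y$. The average of (\ref{eqerr}) is $\psi(0) (n \bar\alpha - \bar B)$. Apply the two lemmas and divide by $n! \, k!$.
\end{proof}

Next we recover $Y$ from $Z$. Define rational weights $w_0, \ldots, w_{k-1}$ by the triangular system
\begin{equation} \label{eqw}
r w_s + \sum_{c=s}^{k-1} \frac{k+1}{c+1} \, w_c = 1, \qquad 0 \leq s \leq k-1.
\end{equation}
For $0 \leq b \leq k$ and $0 \leq s \leq k-1$, let
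\[
p(b,s) = \sum_{c=s}^{k-1} w_c \, \frac{\binom{b}{s} \binom{k-b}{c-s}}{\binom{k}{c}}.
\]
The fraction is the probability that a random set of $c$ labels meets a given set of $b$ labels in $s$ elements.

\begin{lemma} \label{L4}
The weights $w_c$ are nonnegative, and
\[
r \, p(k,s) + \sum_{b=0}^k p(b,s) = 1 \quad \text{for all $s$}, \qquad\quad \sum_{s=0}^{k-1} p(b,s) = \frac{k}{n} \quad \text{for all $b$}.
\]
\end{lemma}
\begin{proof}
The last equation of (\ref{eqw}) gives $w_{k-1} > 0$. Subtracting consecutive equations gives $(r + \frac{k+1}{s+1}) w_s = r w_{s+1}$, so that all $w_s \geq 0$. We have $p(k,s) = w_s$, and for $s \leq c$,
\[
\sum_{b=0}^k \binom{b}{s} \binom{k-b}{c-s} = \binom{k+1}{c+1} = \frac{k+1}{c+1} \binom{k}{c}.
\]
So the first identity is (\ref{eqw}). For every $b$, $\sum_s p(b,s) = \sum_c w_c$. Summing the first identity over $s$ shows that $n \sum_c w_c = k$.
\end{proof}

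We define an operator $T$ on marked variables and on functions $\varphi : [0,k] \rightarrow \mathbb{R}$. With $\mathbb{E}_c$ the average over all pairs $(A,e)$ with $|A| = c$ and $e \notin A$,
\begin{equation} \label{eqT}
TX = \sum_{c=0}^{k-1} w_c \, \mathbb{E}_c \, X^{A,e}, \qquad
(T\varphi)(q) = \sum_{c=0}^{k-1} w_c \, \mathbb{E}_c \, \varphi(1 + |Q \cap A|) = \sum_{s=0}^{k-1} p(q,s) \varphi(s+1).
\end{equation}
Here $Q$ is any set of $q$ labels.

\begin{proposition} \label{P2}
$TZ = Y$.
\end{proposition}
\begin{proof}
We have $X(i,f)^{A,e} = X(i,f')^{F \cap A, e}$, where $f'$ is the restriction of $f$ to $F \cap A$. Let $(i,f)$ and $(A,e)$ be independent and uniform, with $|F|=b$ and $|A|=c$. The distribution of $(i,f',e)$ is invariant under permutations of the nodes and under permutations of the labels. These act transitively on the triples with a given value $s$ of $|F \cap A|$, so the triple is uniform given $s$. Hence $T X_b = \sum_s p(b,s) Y_s$, and the claim follows from Lemma \ref{L4}.
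\end{proof}

\begin{proposition} \label{P3}
Let $\lambda$ be a real number such that
\begin{equation} \label{eqpsi}
\psi(q) \geq (T\psi)(q) + \lambda - q, \qquad 0 \leq q \leq k.
\end{equation}
Then, for every combination $X$ of marked variables,
\[
\Omega(TX) \leq \Omega(X) - \lambda H(X) + \sigma(X).
\]
\end{proposition}
\begin{proof}
First let $X$ be a single marked variable. A chain for $X$ is also a chain for $X^{A,e}$, with the same sizes. The thresholds for labels in $A$ are unchanged, the threshold for $e$ becomes $0$, and the others become $h_t$. So $Q_t(z)$ becomes $(Q_t(z) \cap A) \cup \{e\}$. Using that $\Omega$ is subadditive, then (\ref{eqT}), and then (\ref{eqpsi}),
\begin{align*}
\Omega(TX) ~\leq~ \sum_c w_c \, \mathbb{E}_c \, \omega(X^{A,e})
&~\leq~ \sum_t \int_0^{h_t} (T\psi)(|Q_t(z)|) \, dz \\
&~\leq~ \sum_t \int_0^{h_t} \big( \psi(|Q_t(z)|) - \lambda + |Q_t(z)| \big) \, dz.
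\end{align*}
By Lemma \ref{L1}(a), the infimum over all chains gives $\Omega(TX) \leq \omega(X) - \lambda H(X) + \sigma(X)$. In general, apply this to $uX$ for $u$ a multiple of the denominators, divide by $u$, and let $u \rightarrow \infty$.
\end{proof}

\begin{theorem} \label{T1}
Let $\psi : [0,k] \rightarrow \mathbb{R}_{\geq 0}$ be nonincreasing, and let $\lambda$ satisfy (\ref{eqpsi}). For every exact repair regenerating code,
\begin{equation} \label{eqT1}
\psi(0) B \leq n (\psi(0) - \lambda) \alpha + K \beta.
\end{equation}
\end{theorem}
\begin{proof}
By (\ref{eqpsi}) with $q=0$, we have $\psi(0) \geq \lambda$. So it is enough to prove (\ref{eqT1}) for $\bar B, \bar\alpha, \bar\beta$. If all $X(i,f)$ are symmetric, the three propositions and (\ref{eqZ}) give
\[
\Omega(Z) ~\leq~ \Omega(TZ) + \psi(0) (n \bar\alpha - \bar B) ~\leq~ \Omega(Z) - \lambda n \bar\alpha + K \bar\beta + \psi(0) (n \bar\alpha - \bar B).
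\]
As $\Omega(Z)$ is finite, this is the claim.

We reduce the general case to the symmetric one. The encoding and repair conditions are functional relations on the support of $M$. By continuity of entropy we may therefore assume that $M$ has rational probabilities. For a multiple $u$ of their denominators, let $\tilde M$ be uniform on the sequences of length $u$ whose empirical distribution is the distribution of $M$. Apply the code to each coordinate of $\tilde M$. The result is again an exact repair code.

A function $\Phi$ of $M$, applied to each coordinate, gives a variable that is uniform on the sequences whose empirical distribution is the distribution of $\Phi(M)$. By Stirling's formula its entropy is $u H(\Phi(M)) + O(\log u)$. The coordinate permutations act transitively on the values of each node and commute with the helper maps. So all $X(i,f)$ of the new code are symmetric. Apply the symmetric case, divide by $u$, and let $u \rightarrow \infty$.
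\end{proof}

\begin{remark} \label{R1}
The access condition was used only to identify $\bar B$ with $B$. Thus, for any $k \leq d$, the theorem bounds the average information content of $k$ nodes among $d+1$ nodes that repair each other.
\end{remark}

\section{Optimal regenerating codes} \label{Sopt}

For given $\lambda$ we take for $\psi$ the solution of
\begin{equation} \label{eqfix}
\psi(q) = \max \{ 0, \; (T\psi)(q) + \lambda - q \}, \qquad 0 \leq q \leq k.
\end{equation}
This is the Bellman equation of a discounted stopping problem, and the usual contraction argument applies.

\begin{lemma} \label{L5}
For each $1 \leq m \leq k$ there exist $\lambda$ and a nonincreasing $\psi \geq 0$ such that (\ref{eqpsi}) holds, with equality for $q \leq m$, and such that $\psi(0) > 0$ and $\psi(q) = 0$ for $q \geq m$.
\end{lemma}
\begin{proof}
By Lemma \ref{L4}, the right side of (\ref{eqfix}) is a contraction in the maximum norm, with ratio $k/n < 1$. So there is a unique solution $\psi_\lambda$, and $\| \psi_\lambda - \psi_{\lambda'} \| \leq |\lambda - \lambda'| / (1 - k/n)$. In (\ref{eqT}) the number $|Q \cap A|$ grows with $Q$, so that $T$ maps nonincreasing functions to nonincreasing functions. As a limit of iterates that start from the zero function, $\psi_\lambda$ is nonincreasing. Hence
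\[
\delta_\lambda(q) = (T\psi_\lambda)(q) + \lambda - q
\]
is strictly decreasing in $q$ and continuous in $\lambda$. We have $\psi_0 = 0$, so that $\delta_0(m) = -m < 0$, while $\delta_m(m) \geq 0$. Choose $\lambda$ with $\delta_\lambda(m) = 0$. Then $\psi = \psi_\lambda = \max\{0, \delta_\lambda\}$ has all the stated properties.
\end{proof}

\begin{lemma} \label{L6}
For $\psi$ and $\lambda$ as in Lemma \ref{L5}, and for $\mu \in \{m-1, m\}$,
\[
\psi(0) B_\mu = n (\psi(0) - \lambda) \alpha_\mu + K \beta_\mu.
\]
\end{lemma}
\begin{proof}
For a function $\varphi$ put
\[
\langle \varphi \rangle_b = \sum_{Q \subseteq [1,k], \; |Q| \leq \mu} r^{\mu - |Q|} \, \varphi( |Q \cap [1,b]| ), \qquad
\langle \varphi \rangle = r \langle \varphi \rangle_k + \sum_{b=0}^k \langle \varphi \rangle_b.
\]
By (\ref{eqcas}), $\langle 1 \rangle_b = \alpha_\mu$ and $\langle q \rangle_b = b \beta_\mu$. Only arguments $q \leq \mu \leq m$ occur, and for those $(T\psi)(q) - \psi(q) = q - \lambda$. Therefore
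\begin{equation} \label{eqa}
\langle T\psi \rangle - \langle \psi \rangle = K \beta_\mu - \lambda n \alpha_\mu.
\end{equation}

We compute the left side in a second way. The value of $\langle \varphi \rangle_s$ does not change if $[1,s]$ is replaced by another set of $s$ labels. With (\ref{eqT}) this gives $\langle T\psi \rangle_b = \sum_s p(b,s) \langle \psi(q+1) \rangle_s$, and with Lemma \ref{L4},
\begin{equation} \label{eqb}
\langle T\psi \rangle - \langle \psi \rangle = \sum_{b=0}^{k-1} \langle \psi(q+1) - \psi(q) \rangle_b - (r+1) \langle \psi \rangle_k.
\end{equation}
The right side is a linear form in $\psi(0), \ldots, \psi(k)$. We find its coefficients by substituting $y^q$ for $\psi(q)$. The polynomial $\langle y^q \rangle_b$ is the coefficient of $x^\mu$ in $(1+xy)^b (1+x)^{k-b} / (1-rx)$. Summation of a geometric series gives
\[
(y-1) \sum_{b=0}^{k-1} (1+xy)^b (1+x)^{k-b} - (r+1)(1+xy)^k = \frac{(1-rx)(1+xy)^k - (1+x)^{k+1}}{x}.
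\]
Divide by $1-rx$ and take the coefficient of $x^\mu$. The right side of (\ref{eqb}) becomes $\binom{k}{\mu+1} y^{\mu+1} - \kappa$, with $\kappa$ independent of $y$. For $y=1$ it equals $-(r+1)\alpha_\mu$, so that $\kappa = n \alpha_\mu - B_\mu$. Thus
\[
\langle T\psi \rangle - \langle \psi \rangle = \binom{k}{\mu+1} \psi(\mu+1) - (n \alpha_\mu - B_\mu) \psi(0).
\]
The first term on the right is absent for $\mu = k$, and otherwise vanishes because $\mu+1 \geq m$. Comparison with (\ref{eqa}) completes the proof.
\end{proof}

\begin{lemma} \label{L7}
For $0 \leq m \leq k$, $\alpha_m = (r+1) \beta_m + \binom{k-1}{m}$. For $1 \leq m \leq k$, $\alpha_{m-1} \beta_m - \alpha_m \beta_{m-1} > 0$.
\end{lemma}
\begin{proof}
As in \cite{DLW20}, $\alpha_m$ and $\beta_m$ are the coefficients of $x^m$ in $(1+x)^k/(1-rx)$ and $x(1+x)^{k-1}/(1-rx)$. This gives the first claim. It follows that
\begin{align*}
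\alpha_{m-1} \beta_m - \alpha_m \beta_{m-1} &= \binom{k-1}{m-1} \beta_m - \binom{k-1}{m} \beta_{m-1} \\
&= \sum_{i=0}^{m-1} r^i \left( \binom{k-1}{m-1} \binom{k-1}{m-1-i} - \binom{k-1}{m} \binom{k-1}{m-2-i} \right).
\end{align*}
Binomial coefficients are strictly log-concave, so all terms are nonnegative and the term with $i=0$ is positive.
\end{proof}

We can now make Theorem \ref{T1} explicit.

\begin{theorem} \label{T2}
For every exact repair $(N,k,d)$ regenerating code, and for $1 \leq m \leq k$,
\[
B ~\leq~ L_m(\alpha,\beta) := \frac{(B_{m-1} \beta_m - B_m \beta_{m-1}) \, \alpha + (\alpha_{m-1} B_m - \alpha_m B_{m-1}) \, \beta}{\alpha_{m-1} \beta_m - \alpha_m \beta_{m-1}}.
\]
\end{theorem}
\begin{proof}
Take $\psi$ and $\lambda$ from Lemma \ref{L5}, and divide (\ref{eqT1}) by $\psi(0)$. This bounds $B$ by a linear form in $(\alpha,\beta)$. By Lemma \ref{L6} the form has value $B_\mu$ at $(\alpha_\mu,\beta_\mu)$, for $\mu = m-1$ and $\mu = m$. So has $L_m$, and by Lemma \ref{L7} the two points are linearly independent.
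\end{proof}

\begin{corollary} \label{C1}
The optimal exact repair trade-off is
\[
B^*(\alpha,\beta) = \min \{ k\alpha, \, L_1(\alpha,\beta), \ldots, L_k(\alpha,\beta) \}.
\]
That is, every code has $B \leq B^*(\alpha,\beta)$, and for all rational $\alpha, \beta > 0$ and all $N > d$ there is a linear $(N,k,d)$ code whose parameters are a positive multiple of $(\alpha, \beta, B^*(\alpha,\beta))$.
\end{corollary}
\begin{proof}
The upper bound is the theorem together with the access condition. By Lemma \ref{L7}, the ratios $\beta_m/\alpha_m$ increase from $0$ to $1/(r+1)$. If $\alpha \geq (r+1)\beta$, then for some $m$ the pair $(\alpha,\beta)$ is a nonnegative rational combination of $(\alpha_{m-1},\beta_{m-1})$ and $(\alpha_m,\beta_m)$. After scaling, the corresponding direct sum of cascade codes has file size $L_m(\alpha,\beta)$. If $\alpha < (r+1)\beta$, then after scaling a direct sum of cascade codes with $m=k$ has file size $k\alpha$.
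\end{proof}

In particular, nonlinear codes do no better than linear codes, and the trade-off does not depend on $N$. We also find which part of the functional repair bound survives under exact repair. The range $r+1 < \alpha/\beta \leq r+1+1/(r+2)$ was left open in \cite{SRKR12}.

\begin{corollary} \label{C2}
Let $k \geq 2$ and $\alpha, \beta > 0$. Then $B^*(\alpha,\beta)$ equals the smallest of the bounds (\ref{eqfr}) if and only if
\[
\frac{\alpha}{\beta} \geq d \qquad \text{or} \qquad \frac{\alpha}{\beta} \leq r+1 + \frac{1}{1 + (r+1) + \cdots + (r+1)^{k-2}}.
\]
\end{corollary}
\begin{proof}
The two limits are $\alpha_1/\beta_1$ and $\alpha_{k-1}/\beta_{k-1}$. By Lemma \ref{L7}, the gap in (\ref{eqfr}) at $(\alpha_m,\beta_m,B_m)$ is
\[
\Delta_\ell(m) = \binom{k}{m+1} - \ell \binom{k-1}{m} + \binom{\ell}{2} \beta_m \geq 0.
\]
We have $\Delta_k(0) = \Delta_k(1) = 0$, $\Delta_1(k-1) = \Delta_1(k) = 0$ and $\Delta_0(k)=0$. This gives equality in the two stated ranges.

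Between those ranges, $(\alpha,\beta,B^*)$ is a positive combination of one or two triples (\ref{eqcas}), among which there is one with $m \leq k-2$ and one with $m \geq 2$. For $m \leq k-2$, both $\Delta_0(m) = \binom{k}{m+1}$ and $\Delta_1(m) = \binom{k-1}{m+1}$ are positive. For $m \geq 2$ we have $\beta_m \geq \binom{k-1}{m-1} > \binom{k-2}{m-1}$, and so for $\ell \geq 2$,
\[
\Delta_\ell(m) > \sum_{J \subseteq [1,k], \; |J| = m+1} \left( 1 - |J \cap [1,\ell]| + \binom{|J \cap [1,\ell]|}{2} \right) \geq 0.
\]
Thus each of the bounds (\ref{eqfr}) exceeds $B^*$.
\end{proof}

We return to the example $(k,d) = (2p,3p)$, $(\alpha,\beta) = (2p,1)$ of \cite{D15}. The functional repair bound is $(21p^2+3p)/6$. For linear codes, the choice made there in \cite[Theorem 4.2]{D15} gives $(20p^2+6p)/6$. The pair $(2p,1)$ is the combination of $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$ with coefficients $(p-1)/(4p-2)$ and $1/(4p-2)$, so the optimal value is $B^* = (19p^2+5p)/6$.

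\appendix

\section{Two worked outer bounds} \label{Aex}

(The case $k=d$) Here $r=0$, $n=k+1$ and $K = \binom{n}{2}$. The only nonzero weight is $w_{k-1} = k/n$, so that
\[
(T\psi)(q) = \frac{q \, \psi(q) + (k-q) \, \psi(q+1)}{n}.
\]
For $\lambda = m$ the solution of (\ref{eqfix}) is
\[
\psi(q) = \frac{n}{n-q} \binom{m-q+1}{2} \quad \text{for $q \leq m$,} \qquad \psi(q) = 0 \quad \text{for $q \geq m$.}
\]
Theorem \ref{T1} then gives (\ref{eqkd}) for arbitrary codes, which is the result of \cite{T26}. For $k=3$ and $m=2$ we have $\psi = (3, 4/3, 0, 0)$, and we recover the bound $3B \leq 4\alpha + 6\beta$ of \cite{T14}.

\bigskip

\noindent (The case $k=4$, $d=5$) Here $r=1$, $n=6$, $K=14$ and $(w_0,w_1,w_2,w_3) = (1,6,21,56)/126$. For $m=2$ we take $\lambda = 133/69$. Table \ref{Tab2} verifies (\ref{eqfix}), and Theorem \ref{T1} gives $189 B \leq 336 \alpha + 966 \beta$, or $9B \leq 16\alpha + 46\beta$.

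\begin{table}[H]
\begin{center}
\begin{tabular}{l@{\hspace{8mm}}ccccc}
\toprule
$q$ &0 &1 &2 &3 &4 \\
\midrule
$69 \, (T\psi)(q)$ &56 &20 &5 &$5/3$ &$2/3$ \\
$69 \, (\lambda - q)$ &133 &64 &$-5$ &$-74$ &$-143$ \\
\midrule
$69 \, \psi(q)$ &189 &84 &0 &0 &0 \\
\bottomrule
\end{tabular}
\end{center}
\caption{The function $\psi$ for $(k,d)=(4,5)$ and $m=2$.}
\label{Tab2}
\end{table}

The complete trade-off is
\[
B \leq 14\beta, \qquad 9B \leq 16\alpha + 46\beta, \qquad 17B \leq 44\alpha + 49\beta, \qquad B \leq 3\alpha + 2\beta, \qquad B \leq 4\alpha,
\]
with corners $(\alpha,\beta,B) = (5,1,14)$, $(11,4,40)$, $(15,7,59)$ and $(16,8,64)$.

\begin{thebibliography}{99}

\bibitem{CY02} T. H. Chan and R. W. Yeung. On a relation between information inequalities and group theory. \emph{IEEE Trans. Inform. Theory}, 48(7), 2002.

\bibitem{CE79} T. M. Cover and A. El Gamal. Capacity theorems for the relay channel. \emph{IEEE Trans. Inform. Theory}, 25(5), 1979.

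\bibitem{DGWWR10} A. G. Dimakis, P. B. Godfrey, Y. Wu, M. J. Wainwright and K. Ramchandran. Network coding for distributed storage systems. \emph{IEEE Trans. Inform. Theory}, 56(9), 2010.

\bibitem{D14} I. M. Duursma. Outer bounds for exact repair codes. arXiv:1406.4852, 2014.

\bibitem{D15} I. M. Duursma. Shortened regenerating codes. arXiv:1505.00178, 2015.

\bibitem{DLW20} I. Duursma, X. Li and H.-P. Wang. Multilinear algebra for distributed storage. arXiv:2006.08911, 2020.

\bibitem{EM16} M. Elyasi and S. Mohajer. Determinant coding: a novel framework for exact-repair regenerating codes. \emph{IEEE Trans. Inform. Theory}, 62(12), 2016.

\bibitem{EM19} M. Elyasi and S. Mohajer. Cascade codes for distributed storage systems. arXiv:1901.00911, 2019.

\bibitem{EMT15} M. Elyasi, S. Mohajer and R. Tandon. Linear exact repair rate region of $(k+1,k,k)$ distributed storage systems: a new approach. In \emph{Proc. IEEE ISIT}, 2015.

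\bibitem{MT15} S. Mohajer and R. Tandon. New bounds on the $(n,k,d)$ storage systems with exact repair. In \emph{Proc. IEEE ISIT}, 2015.

\bibitem{PK15} N. Prakash and M. N. Krishnan. The storage-repair-bandwidth trade-off of exact repair linear regenerating codes for the case $d=k=n-1$. arXiv:1501.03983, 2015.

\bibitem{SPK16} B. Sasidharan, N. Prakash, M. N. Krishnan, M. Vajha, K. Senthoor and P. V. Kumar. Outer bounds on the storage-repair bandwidth tradeoff of exact-repair regenerating codes. arXiv:1606.04467, 2016.

\bibitem{SSK13} B. Sasidharan, K. Senthoor and P. V. Kumar. An improved outer bound on the storage-repair-bandwidth tradeoff of exact-repair regenerating codes. arXiv:1312.6079, 2013.

\bibitem{SRKR12} N. B. Shah, K. V. Rashmi, P. V. Kumar and K. Ramchandran. Distributed storage codes with repair-by-transfer and nonachievability of interior points on the storage-bandwidth tradeoff. \emph{IEEE Trans. Inform. Theory}, 58(3), 2012.

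\bibitem{T14} C. Tian. Characterizing the rate region of the $(4,3,3)$ exact-repair regenerating codes. \emph{IEEE J. Sel. Areas Commun.}, 32(5), 2014. arXiv:1312.0914.

\bibitem{T26} C. Tian. Exact storage--repair-bandwidth tradeoff for $(n,k,d=k)$ exact-repair regenerating codes. arXiv:2611.40189, 2026.

\bibitem{TSAVK15} C. Tian, B. Sasidharan, V. Aggarwal, V. A. Vaishampayan and P. V. Kumar. Layered exact-repair regenerating codes via embedded error correction and block designs. \emph{IEEE Trans. Inform. Theory}, 61(4), 2015.

\bibitem{ZY98} Z. Zhang and R. W. Yeung. On characterization of entropy function via information inequalities. \emph{IEEE Trans. Inform. Theory}, 44(4), 1998.

\end{thebibliography}

\end{document}
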